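\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Characterization of the closed three-manifolds carrying solutions of the Dirac-Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\bf Abstract} {\small We determine the closed three-manifolds on which the Dirac-Einstein functional, with no restriction on the conformal class, has a non-trivial critical point: they are exactly the spherical space forms. We first show that the equations force the fundamental group to be finite. Then, on every spherical space form and for every spin structure, we construct infinitely many solutions, with non-constant scalar curvature and unbounded energy.}

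\tableofcontents

\section{Introduction and statement of the results}

Let $M$ be a closed, connected, oriented three-manifold with a spin structure. The interaction of a gravitational field with a fermion of unit mass is governed by the energy
$$\mathcal{E}(g,\psi)=\int_M \left(R_g+\langle D_g\psi,\psi\rangle-|\psi|^2\right)dv_g .$$
Here $g$ is a Riemannian metric, with scalar curvature $R_g$ and Dirac operator $D_g$, and $\psi$ is a spinor. By \cite{BG} and \cite[Theorem 2.4]{KF}, the critical points of $\mathcal E$ are the solutions of the Dirac-Einstein system
\begin{equation}\label{DE}
\left\{\begin{array}{l}
\frac12R_g\,g-\Ric_g=\frac14T_\psi\\[4pt]
D_g\psi=\psi
\end{array}\right.\qquad\text{on }M,
\end{equation}
where $T_\psi(X,Y)=\re\langle X\cdot\nabla_Y\psi+Y\cdot\nabla_X\psi,\psi\rangle$. Solutions are understood to be smooth. The trace of the first equation is $R_g=|\psi|^2$. If $\psi\equiv0$ the system just says that $g$ is flat, and we call a solution \emph{non-trivial} if $\psi\not\equiv0$.

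The Riemannian theory of \eqref{DE} was developed by Kim and Friedrich \cite{KF}; see \cite{FSY} for the Lorentzian model. In dimension three, Friedrich \cite{Fr} classified the complete simply connected solutions of constant non-zero scalar curvature: they are the round sphere and a one-parameter family of left-invariant metrics on $S^3$. Belgun \cite{Be} showed that Sasakian solutions have constant scalar curvature, and Kim \cite{Kim} proved a local existence theorem. To our knowledge, all the closed three-dimensional examples found so far are locally homogeneous, and the only known topological obstruction is the one coming from the sign of $R_g$.

Maalaoui and Martino \cite{MM} started the variational study of $\mathcal E$ by restricting it, as a first step, to a conformal class. They described the Palais-Smale sequences of the restricted functional and gave an existence criterion of Aubin type. The conformal problem has been developed further in \cite{BM,GMM,MM4,XXY}. Its solutions satisfy the Dirac equation and the trace of the Einstein equation. For the whole system, compactness results under geometric bounds are proved in \cite{MM2}.

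In this paper we settle the existence problem for the whole system.

\begin{theorem}\label{main}
Let $M$ be a closed, connected, oriented three-manifold with any spin structure. The following are equivalent:
\begin{itemize}
\item[i)] the system \eqref{DE} has a non-trivial solution on $M$;
\item[ii)] the system \eqref{DE} has infinitely many non-trivial solutions on $M$, with pairwise non-isometric metrics;
\item[iii)] $M$ is diffeomorphic to a spherical space form $S^3/\Gamma$.
\end{itemize}
\end{theorem}

\begin{remark}
In particular there are no solutions on $S^1\times S^2$ or on a non-trivial connected sum of spherical space forms, although these manifolds have metrics of positive scalar curvature. The sign of the coupling in $\mathcal E$ is the one of \cite{MM}. The opposite sign, which is also allowed in \cite{KF} and gives $R_g\le0$, is not treated here.
\end{remark}

The theorem combines an obstruction with an existence result. The obstruction holds for any number of fermions, with arbitrary masses.

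\begin{theorem}\label{obstruction}
Let $m_1,\dots,m_p\in\R\setminus\{0\}$. Assume that $M$ carries a metric $g$ and spinors $\psi_1,\dots,\psi_p$, not all zero, such that
\begin{equation}\label{many}
D_g\psi_i=m_i\psi_i,\qquad \frac12R_g\,g-\Ric_g=\frac14\sum_i m_iT_{\psi_i}.
\end{equation}
Then $\pi_1(M)$ is finite.
\end{theorem}

The proof rests on a pointwise identity, \eqref{identity} below. It shows that $g$ has positive conformal Ricci curvature in the sense of Shen and Ye \cite{SY}.

\begin{theorem}\label{existence}
Let $M$ be a spherical space form, with any orientation and any spin structure. For every large integer $j$ there is a non-trivial solution $(g_j,\psi_j)$ of \eqref{DE} on $M$ such that:
\begin{itemize}
\item[i)] $j^{-1/2}\mathcal E(g_j,\psi_j)$ converges to a positive number as $j\to\infty$;
\item[ii)] $j^{-1}g_j$ converges uniformly to a metric which is locally a Berger sphere;
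\item[iii)] the scalar curvature of $g_j$ is not constant.
\end{itemize}
\end{theorem}

Let us explain the construction. Up to scaling, we look for critical points of the product of $\int_M R_g\,dv_g$ with the Rayleigh quotient of $D_g$, among metrics invariant under a circle action. One could try to use the $j$-th eigenvalue in place of the Rayleigh quotient. However, eigenvalues may be multiple, and critical metrics of eigenvalue functionals produce in general a system with several spinors, as in \cite{Ed}. In order to obtain a single spinor we apply Morse theory in the metric and the spinor together.

The problem is not a small perturbation of a known solution, since eigenspinors of high frequency need not be equidistributed. Their effect on the metric turns out to be small in all but finitely many directions. In these remaining directions we control the critical point through its Morse index. By Weyl's law the index gives an upper bound for the critical level, and a sharp inequality shows that this bound is compatible with the min-max lower bound only near one Berger metric. Index bounds for min-max points are classical \cite{LS}, and the idea of combining them with eigenvalue counting goes back to Bahri and Lions \cite{BL}.

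\section{Finiteness of the fundamental group}

In this section we prove Theorem \ref{obstruction}. Throughout the paper $\Delta=\operatorname{div}\nabla$. We write $R=R_g$ and $w=\sum_i|\psi_i|^2$. The trace of \eqref{many} gives $R=\sum_im_i^2|\psi_i|^2$. For an orthonormal basis $e_1,e_2,\nu$ of a tangent space, we set
$$P\psi=e_1\cdot\nabla_{e_1}\psi+e_2\cdot\nabla_{e_2}\psi,\qquad
\Theta=\sum_i\left(|\nabla_{e_1}\psi_i|^2+|\nabla_{e_2}\psi_i|^2+|P\psi_i|^2\right).$$

\begin{lemma}\label{lemid}
We have $w\le\frac83$, $|\nabla w|^2\le4w\Theta$, and
\begin{equation}\label{identity}
4\Ric(\nu,\nu)+\frac12\Delta w=\frac14Rw+\Theta .
\end{equation}
\end{lemma}

\begin{proof}
If $D_g\psi=m\psi$, the Schr\"odinger-Lichnerowicz formula gives
\begin{equation}\label{SL}
\frac12\Delta|\psi|^2=|\nabla\psi|^2+\left(\frac R4-m^2\right)|\psi|^2 .
\end{equation}
Since $|\nabla\psi|^2\ge\frac13m^2|\psi|^2$, we get $\frac12\Delta w\ge R\left(\frac w4-\frac23\right)$. At a maximum point of $w$ we have $R>0$, so $w\le\frac83$.

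Next we write the Dirac equation as $\nu\cdot\nabla_\nu\psi=m\psi-P\psi$. It implies $\re\langle\nabla_\nu\psi,\psi\rangle=\re\langle\nu\cdot P\psi,\psi\rangle$, and the bound for $\nabla w$ follows from the Cauchy-Schwarz inequality. Taking squared norms in the same equation and using \eqref{SL}, we find
\begin{align*}
2m\re\langle P\psi,\psi\rangle&=m^2|\psi|^2-|\nabla_\nu\psi|^2+|P\psi|^2\\
&=-\frac12\Delta|\psi|^2+\frac R4|\psi|^2+|\nabla_{e_1}\psi|^2+|\nabla_{e_2}\psi|^2+|P\psi|^2 .
\end{align*}
On the other hand, the Einstein equation gives
$$\Ric(\nu,\nu)=\frac12\sum_im_i\re\langle m_i\psi_i-\nu\cdot\nabla_\nu\psi_i,\psi_i\rangle=\frac12\sum_im_i\re\langle P\psi_i,\psi_i\rangle .$$
The last two formulas yield \eqref{identity}.
\end{proof}

One could now invoke a generalized Bonnet-Myers theorem \cite{SY,CR}. We include the argument of \cite{SY}, which is short in dimension three.

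\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $f_0=-w/8$ and $W=Rw/16$. By Lemma \ref{lemid} we have $|\nabla f_0|^2\le\Theta/6$, and therefore
$$\Ric(\nu,\nu)-\Delta f_0-|\nabla f_0|^2\ge W\ge0$$
for every unit vector $\nu$. The mean value $\overline W$ is positive. We solve $\Delta v=W-\overline W$ and put $f=f_0+\varepsilon v$. For a small $\varepsilon>0$ we obtain
\begin{equation}\label{confric}
\Ric(\nu,\nu)-\Delta f-\frac12|\nabla f|^2\ge(1-\varepsilon)W+\varepsilon\overline W-\varepsilon^2|\nabla v|^2\ge c>0 .
\end{equation}
Consider a minimizing geodesic of the complete metric $\tilde g=e^{2f}g$ on the universal cover. We parametrize it by $g$-arclength on $[0,\ell]$ and call $\nu$ its velocity. Then $\nabla_\nu\nu$ is the normal part of $\nabla f$, so that $f''=\nabla^2f(\nu,\nu)+|\nabla f|^2-(f')^2$ along the curve. The formula
$$\Ric_{\tilde g}=\Ric-\nabla^2f+df\otimes df-(\Delta f+|\nabla f|^2)g$$
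gives $\Ric_{\tilde g}(\nu,\nu)=\Ric(\nu,\nu)-\Delta f-f''$. By the second variation formula, for $\chi$ vanishing at the endpoints,
$$\int_0^\ell e^{-f}\left(2(\chi')^2-\Ric_{\tilde g}(\nu,\nu)\chi^2\right)\ge0 .$$
We take $\chi=e^{f/2}\varphi$ and integrate by parts the term containing $f''$. Using \eqref{confric},
$$2\int_0^\ell(\varphi')^2\ge\int_0^\ell\left(\Ric(\nu,\nu)-\Delta f-\frac12(f')^2\right)\varphi^2\ge c\int_0^\ell\varphi^2 .$$
Hence $\ell\le\pi\sqrt{2/c}$, and the universal cover is compact.
\end{proof}

\section{Invariant metrics, spaces of variations and splitting}

From now on $M=S^3/\Gamma$. A finite subgroup of $SO(4)$ acting freely on $S^3$ is conjugate in $O(4)$ to a subgroup of $U(2)$, see \cite[Section 4]{Sc}, so we assume $\Gamma\subset U(2)$. Then $\Gamma$ commutes with the Hopf circle action, and it acts by rotations on the base $(S^2,g_0)$, which we take of curvature one.

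\emph{All functions and tensors on $S^2$ are assumed to be $\Gamma$-invariant}, and we identify them with their lifts to $M$. Integrals without a domain, as well as the spaces $L^p$ and $H^\tau$, refer to $S^2$ with its area normalized to one. We write $\|\cdot\|_p$ for the $L^p$ norm and $(\cdot,\cdot)$ for the $L^2$ product.

Let $\omega_0$ be the area form of $g_0$, and let $\theta$ be the multiple of the standard connection form such that $d\theta=b_0\omega_0$, with $b_0=2/\sqrt3$. Let $\xi$ be the vertical field with $\theta(\xi)=1$. Given functions $\phi$, $N>0$ and $B$ with $\int B=1$, we consider
\begin{equation}\label{metric}
g=e^{2\phi}g_0+N^2(\theta+a)^2,\qquad da=b_0(B-1)\omega_0,\quad d^*a=0 .
\end{equation}
Thus $a=\mathcal KB$, where $\mathcal K$ is a pseudodifferential operator of order $-1$. The scalar curvature of $g$ is
$$R_g=2e^{-2\phi}\left(1-\Delta\phi-\frac{\Delta N}N\right)-\frac{b_0^2}2N^2B^2e^{-4\phi},$$
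with $\Delta=\Delta_{g_0}$. In particular the Berger metric $\bar g=g_0+\theta^2$ has scalar curvature $\frac43$, and $\int_MR_g\,dv_g=\frac43\operatorname{Vol}(M,\bar g)\,S$, where
\begin{equation}\label{S}
S=\int\left(\frac32N(1-\Delta\phi)-\frac12N^3B^2e^{-2\phi}\right).
\end{equation}

The flow of $\xi$ lifts to a periodic flow on the spinor bundle of $(M,\bar g)$. We can therefore fix $k\in\R$ such that the space $\Hh$ of the $L^2$ spinors with $\mathcal L_\xi\eta=ik\eta$ is not zero. As in \cite{AB}, its elements are the $\Gamma$-invariant sections of a Hermitian bundle $E$ of rank two over $S^2$. The operator $D_{\bar g}$ induces a self-adjoint operator $D_0$ of Dirac type on $E$. It is invertible, because $R_{\bar g}>0$.

Let $\bar e_1,\bar e_2$ be the $\theta$-horizontal lifts of a local orthonormal frame of $S^2$. We identify the spinor bundles of $\bar g$ and $g$ by sending the frame $\bar e_1,\bar e_2,\xi$ to
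$$e_1=e^{-\phi}(\bar e_1-a(\bar e_1)\xi),\qquad e_2=e^{-\phi}(\bar e_2-a(\bar e_2)\xi),\qquad e_3=N^{-1}\xi .$$

\begin{lemma}
Let $\eta\in\Hh$ be smooth and let $\psi=N^{-1/2}e^{-\phi/2}\eta$. Then
\begin{equation}\label{mu}
\frac{\int_M\langle D_g\psi,\psi\rangle dv_g}{\int_M|\psi|^2dv_g}=\frac{((D_0+V)\eta,\eta)}{\int e^\phi|\eta|^2}=:\mu ,
\end{equation}
where $V$ is the Hermitian endomorphism of $E$ given by
\begin{equation}\label{V}
V\eta=-ik\,a\cdot\eta+ik\left(\frac{e^\phi}N-1\right)\xi\cdot\eta\pm\frac{b_0}4\left(NBe^{-\phi}-1\right)\eta .
\end{equation}
The sign depends only on the orientation.
\end{lemma}

\begin{proof}
In the trivialization defined by an orthonormal frame, with dual frame $(e^i)$, the local formula for the three-dimensional Dirac operator gives
$$\re\langle D_g\psi,\psi\rangle=\sum_i\re\langle e_i\cdot\partial_{e_i}\psi,\psi\rangle\pm\frac14*\Big(\sum_ie^i\wedge de^i\Big)|\psi|^2 .$$
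For our frame, $e^1\wedge de^1=e^2\wedge de^2=0$ and $*(e^3\wedge de^3)=\pm b_0NBe^{-2\phi}$. The frame is invariant under the flow, so $\partial_\xi\psi=ik\psi$. Derivatives of the real factor $N^{-1/2}e^{-\phi/2}$ do not contribute to the real part. We multiply by $dv_g=Ne^{2\phi}dv_{\bar g}$ and compare with the same formula for $\bar g$.
\end{proof}

The functional that we are going to study is
$$F(\phi,N,B,\eta)=S\,\mu .$$

\begin{remark}
Let $\Gamma$ be trivial, $k=0$, $\phi=0$, $B=1$ and $N=z/b_0$ constant. On a lowest positive eigenspinor of $S^2$, the functional $F$ is a multiple of $(4z-z^3)(4\pm z)$. The critical points $z=1$ and $z=\sqrt5-1$, for the two signs, correspond to the round metric and to the Sasakian solution of positive scalar curvature in \cite{KF}.
\end{remark}

Let $\lambda_j(\phi)$ be the $j$-th positive eigenvalue, with multiplicity, of the problem $D_0\eta=\lambda e^\phi\eta$ in $\Hh$. We put $A(\phi)=\int e^{2\phi}$.

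\begin{lemma}\label{weyl}
There is $c_0>0$ such that $\lambda_j(\phi)^2A(\phi)/j\to c_0$ as $j\to\infty$, uniformly for $\phi$ in compact subsets of $C^0$.
\end{lemma}

\begin{proof}
Assume first that $\phi$ is smooth. Up to a bounded term, $e^{-\phi/2}D_0e^{-\phi/2}$ is a self-adjoint operator of Dirac type for $e^{2\phi}g_0$ which anticommutes with Clifford multiplication by $\xi$. The spectrum of this operator on $\Hh$ is symmetric. By Weyl's law for invariant sections \cite{BH}, the number of its eigenvalues in $[-\Lambda,\Lambda]$ is asymptotic to $cA(\phi)\Lambda^2$, with $c>0$ independent of $\phi$. A bounded term does not change the asymptotics, so the claim holds for smooth $\phi$.

In general, the numbers $1/\lambda_j(\phi)$ are the positive max-min values of $(D_0^{-1}\eta,\eta)/\int e^{-\phi}|\eta|^2$. Hence $|\log\lambda_j(\phi)-\log\lambda_j(\tilde\phi)|\le\|\phi-\tilde\phi\|_\infty$, and we conclude by approximation.
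\end{proof}

We now fix a large integer $j$ and set
$$\lambda=\lambda_j(0),\qquad s=\frac{21}{20},\qquad t=\frac8{15}.$$
We will use that $\frac12<t<\frac58$, $t^2<\frac58(1-t)$ and $1<s<\min\{2t,\frac98\}$. Let $f_l$ be the component of a function $f$ in the spherical harmonics of degree $l$, so that $\|f\|_{H^\tau}^2=\sum(1+l)^{2\tau}\|f_l\|_2^2$. The function $B$ will have a small part oscillating at frequency $\lambda$. For this reason we introduce the norms
$$\|f\|_Z^2=\sum_l(\lambda+l)^{2t}\|f_l\|_2^2,\qquad
\|f\|_Y^2=\sum_l\min\{(1+l)^{2s},(\lambda+l)^{2t}\}\|f_l\|_2^2 .$$
Uniformly in $\lambda\geq1$, the norm of $Z$ is equivalent to $\|f\|_{H^t}+\lambda^t\|f\|_2$, the space $Y$ is the sum $H^s+Z$, and $Y\subset H^t\subset L^4$. We recall the product rules in dimension two:
$$H^s\cdot H^\tau\subset H^\tau\quad(|\tau|\le s),\qquad H^{s/2}\cdot H^{s/2}\subset H^{s-1}.$$
By the first one, multiplication by an $H^s$ function is bounded on $Y$ and on $Z$, uniformly in $\lambda$. Moreover,
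\begin{equation}\label{Zsmall}
\|f\|_{H^\tau}\le\lambda^{\tau-t}\|f\|_Z,\qquad 0\le\tau\le t .
\end{equation}

To remove the scaling and the conformal group of $S^2$, we impose $\phi_0=\phi_1=0$. We write
$$N=1+u,\qquad B=1+\beta+2\phi-3(u-u_0),\qquad \beta_0=0,$$
and we use $h=(\phi,u,\beta)$ as the variable. Expanding \eqref{S} we find
\begin{equation}\label{expansion}
S=1+Q(h)+\|\phi\|_2^2+\int\Phi(\phi,u,B-1).
\end{equation}
Here $\Phi$ is smooth, vanishes to third order at the origin, and is a polynomial of degree two in its last argument. With $p_l=l(l+1)-2$, the quadratic form is
$$Q(h)=-\frac32u_0^2+3\|u_1\|_2^2+3\sum_{l\ge2}\left(u_l,u_l+\frac{p_l}2\phi_l\right)-\frac12\|\beta\|_2^2 .$$
We diagonalize $Q$ in a way that depends on a large integer $L$. Let $\gamma_l=1$ for $l\le L$ and $\gamma_l=l$ for $l>L$. We define functions $x,y$ by
$$u=x+y,\qquad x_0=y_1=0,\qquad u_l+\frac{p_l}2\phi_l=\gamma_l(x_l-y_l)\quad(l\ge2).$$
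Then
\begin{equation}\label{phi}
\phi_l=\frac2{p_l}\big((\gamma_l-1)x_l-(\gamma_l+1)y_l\big)\qquad(l\ge2),
\end{equation}
\begin{equation}\label{Q}
Q(h)=3\sum_{l\ge1}\gamma_l\|x_l\|_2^2-3\sum_{l\ge2}\gamma_l\|y_l\|_2^2-\frac32y_0^2-\frac12\|\beta\|_2^2 .
\end{equation}
Our space of variations is the Hilbert space $X$ with norm
$$\|h\|^2=\|x\|_{H^s}^2+\|y\|_{H^s}^2+\|\beta\|_Y^2 .$$
We split it as $X=X^0\oplus X^-\oplus X^+$, and we write $h=h^0+h^-+h^+$. The coordinates of $X^0$ are the $y_l$ with $2\le l\le L$. Those of $X^-$ are $\beta$ and the remaining $y_l$, and that of $X^+$ is $x$. The splitting is orthogonal both for the norm and for $Q$, and $\pm Q$ is positive definite on $X^\pm$. By \eqref{phi},
\begin{equation}\label{lowphi}
X^-\oplus X^+=\{h\in X:\ \phi_l=0\text{ for all }l\le L\}.
\end{equation}
Finally, let $\mathcal B=\B^0\times\B^-\times\B^+$ be the product of the closed balls of radius $r$ in these three spaces. For $h\in\mathcal B$ we can write $B=B^\flat+B^\sharp$, with
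\begin{equation}\label{bounds}
\|\phi\|_{H^{s+1}}+\|u\|_{H^s}+\|B^\flat-1\|_{H^s}+\|B^\sharp\|_Z\le Cr .
\end{equation}
In particular $\|\phi\|_{C^1}+\|u\|_\infty+\|a\|_\infty+\|B-1\|_4+\|V\|_4+|S-1|\le Cr$.

\emph{We will choose first $r$ small, then $L$ large, and then $j$ large.} Constants denoted by $C$ do not depend on these three parameters. The symbol $o(1)$ denotes quantities tending to zero as $j\to\infty$, for fixed $r$ and $L$, uniformly in all the other variables.

\section{Regularity and symmetric criticality}

Here we show that the critical points of $F$ solve the whole system. We always normalize $\int e^\phi|\eta|^2=1$. For $\mu>0$ we define two functions and a one-form on $S^2$ by
$$q_0=\mu^{-1}|\eta|^2,\qquad q_1=\mu^{-1}\langle i\xi\cdot\eta,\eta\rangle,\qquad q_2(v)=\mu^{-1}\langle iv\cdot\eta,\eta\rangle .$$
Denoting variations by a dot, we obtain from \eqref{mu} and \eqref{V}
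\begin{equation}\label{dF}
\begin{split}
\mu^{-1}d_hF[\dot h]={}&dS[\dot h]-S\int e^\phi|\eta|^2\dot\phi\\
&+S\int\left(-k\dot B\,\mathcal K^*q_2+k\,(e^\phi N^{-1})^{\displaystyle\cdot}\,q_1\pm\frac{b_0}4(NBe^{-\phi})^{\displaystyle\cdot}\,q_0\right).
\end{split}
\end{equation}

\begin{proposition}\label{reduction}
Let $h\in\mathcal B$, $\eta\in\Hh\cap H^1$ and $\mu>0$. Assume that $(D_0+V)\eta=\mu e^\phi\eta$ and that $d_hF(h,\eta)=0$ on $X$. Then $h$ and $\eta$ are smooth. Moreover, the metric $\mu^2g$ and a constant multiple of $\psi=N^{-1/2}e^{-\phi/2}\eta$ form a non-trivial solution of \eqref{DE}, with energy $\frac43\operatorname{Vol}(M,\bar g)F(h,\eta)$.
\end{proposition}

\begin{proof}
Varying $B$, $N$ and $\phi$ separately in \eqref{dF}, we get
\begin{equation}\label{EL}
\begin{gathered}
N^3e^{-2\phi}B=\text{const}-kS\,\mathcal K^*q_2\pm\frac{b_0}4SNe^{-\phi}q_0,\\
\Delta\phi=\Phi_1,\qquad(\Delta N-\Phi_2)_l=0\quad(l\ge2),
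\end{gathered}
\end{equation}
where $\Phi_1,\Phi_2$ are fixed smooth functions of $\phi,N,B,|\eta|^2,q_0,q_1$ and $S$. Since $V\in L^4$, the Dirac equation gives $\eta\in W^{1,3}$. Hence $\phi,N,a,\eta$ belong to $C^{0,\alpha}$ for some $\alpha>0$. If they belong to $C^{i,\alpha}$, so does $B$, by the first equation in \eqref{EL}. The Schauder estimates then show that they belong to $C^{i+1,\alpha}$. This proves smoothness.

Let $\hat g=\mu^2g$, so that $D_{\hat g}\psi=\psi$. We multiply $\psi$ by a constant in order to have $\int_M|\psi|^2dv_{\hat g}=\int_MR_{\hat g}\,dv_{\hat g}$, which is positive. At this pair, $\mathcal E$ has the same value and the same first variation as the product of the total scalar curvature with the Rayleigh quotient. This product is scale invariant, and on our family it equals $\frac43\operatorname{Vol}(M,\bar g)F$. Because the Dirac equation holds, the first variation is
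$$\int_M\langle\mathcal G,\dot g\rangle dv_{\hat g},\qquad\mathcal G=\frac12R_{\hat g}\,\hat g-\Ric_{\hat g}-\frac14T_\psi .$$
It vanishes on the space $\mathcal T$ spanned by $\hat g$, by the Lie derivatives of $\hat g$, and by the smooth variations of $h$. The flow of $\xi$ changes $\psi$ only by a phase, so $\mathcal G$ is circle invariant. Thus it suffices to show that $\mathcal T$ contains all the circle invariant symmetric tensors.

An invariant metric is determined by the quotient metric on $S^2$, the function $N$, and an arbitrary one-form $a$. Variations of $N$ and coexact variations of $a$ come from $X$, and exact variations of $a$ are Lie derivatives along vertical fields. It remains to obtain every variation of the quotient metric $\check g=e^{2\phi}g_0$.

There are no non-zero trace-free and divergence-free symmetric tensors on $S^2$. Hence every variation has the form $\mathcal L_W\check g+2\dot\phi\,\check g$, where $W$ and $\dot\phi$ can be made $\Gamma$-invariant by averaging. The first term is induced by the horizontal lift of $W$. The components of $\dot\phi$ of degree $l\ge2$ come from $X$, and the constants come from scaling. Finally, if $f$ has degree one, then
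$$\mathcal L_{\nabla f}\check g=2\big(\langle\nabla f,\nabla\phi\rangle-f\big)\check g .$$
Since $\|\nabla\phi\|_\infty\le Cr$, the map $f\mapsto(\langle\nabla f,\nabla\phi\rangle-f)_1$ is invertible for small $r$. This gives the components of degree one, and so $\mathcal G=0$.
\end{proof}

\section{Estimates for the eigenspinors}

We begin with a Euclidean estimate of spectral cluster type, in the spirit of Sogge \cite{So} and, for rough coefficients, of Smith \cite{Sm}. Let $D=-i(\sigma_1\partial_1+\sigma_2\partial_2)$, where $\sigma_1,\sigma_2$ are Pauli matrices.

\begin{lemma}\label{euclid}
Let $w$ be a real Lipschitz function on $\R^2$ with $|w-1|\le\frac18$, and let $\mu\ge64$. If $v\in H^1(\R^2,\mathbb C^2)$ satisfies $\|v\|_2+\|(D-\mu w)v\|_2\le1$, then
$$\|v\|_p\le C_p\,\mu^{\frac12-\frac3{2p}}\quad(6\le p<\infty),\qquad\int_{|z-z_0|<\rho}|v|^2dz\le C\rho^{\frac13}\quad(z_0\in\R^2,\ \rho\le1).$$
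The constants depend on $w$ only through its Lipschitz constant.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that
\begin{equation}\label{strip}
\int_{|z-z_0|<\rho}|v|^2dz\le C\rho\qquad\text{for }\mu^{-1/2}\le\rho\le1 .
\end{equation}
Let $e$ range over the four vectors $(\pm1,0),(0,\pm1)$. We choose functions $m_e\in C_c^\infty(\{\zeta\cdot e>\frac12\})$ whose sum is one for $\frac34\le|\zeta|\le\frac54$, and we set
$$v_e=m_e(-i\nabla/\mu)v,\qquad v_0=v-\sum_ev_e .$$
Since $w$ is Lipschitz, the kernel of $[m_e(-i\nabla/\mu),w]$ is dominated by a convolution kernel with $L^1$ norm $C/\mu$. Hence $(D-\mu w)v_e$ and $(D-\mu w)v_0$ are bounded in $L^2$. By Plancherel's theorem $\|(D-\mu)v_0\|_2\ge\frac\mu4\|v_0\|_2$, and so $\|v_0\|_2\le C/\mu$.

The current $(\langle\sigma_iv_e,v_e\rangle)_{i=1,2}$ has divergence $2\re\langle i(D-\mu w)v_e,v_e\rangle$, which is bounded in $L^1$. Therefore its flux through any line orthogonal to $e$ is bounded by $C$. Let $\chi$ be a real Schwartz function with $\chi\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. We put $\tilde v=\chi((z-z_0)\cdot e/\rho)\,v_e$ and $\sigma_e=\sigma\cdot e$. Then
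$$|(\tilde v,\sigma_e\tilde v)|\le C\rho,\qquad\|(D-\mu w)\tilde v\|_2\le C/\rho,$$
and the Fourier transform of $\tilde v$ is supported in $\{\zeta\cdot e\ge\frac38\mu\}$. Since $\sigma_eD+D\sigma_e=-2i\partial_e$, we obtain
$$\frac38\|\tilde v\|_2^2\le\frac1\mu\re(D\tilde v,\sigma_e\tilde v)\le C\rho+\frac18\|\tilde v\|_2^2+\frac C{\mu\rho}\|\tilde v\|_2 .$$
As $(\mu\rho)^{-1}\le\rho$, this gives $\|\tilde v\|_2^2\le C\rho$, and \eqref{strip} follows.

\emph{Step 2.} By the Stein-Tomas theorem \cite[Chapter IX]{St}, for $p\ge6$ the Fourier extension operator maps $L^2$ of the circle of radius $\tau$ into $L^p(\R^2)$, with norm $C\tau^{1/2-2/p}$. We use polar coordinates in frequency and the Cauchy-Schwarz inequality. For $\kappa\in[\mu/2,2\mu]$ and $f\in H^1$, this yields
\begin{align*}
\|f\|_p^2&\le C\int_0^\infty\frac{\tau^{1-4/p}\,d\tau}{\mu+(\tau-\kappa)^2}\ \left(\mu\|f\|_2^2+\|(D-\kappa)f\|_2^2\right)\\
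&\le C_p\,\mu^{\frac12-\frac4p}\left(\mu\|f\|_2^2+\|(D-\kappa)f\|_2^2\right).
\end{align*}
Take a partition of unity $(\chi_i)$ subordinate to discs $U_i$ of radius $\mu^{-1/2}$ and centers $z_i$, with bounded overlap and $|\nabla\chi_i|\le C\mu^{1/2}$. With $f=\chi_iv$ and $\kappa=\mu w(z_i)$ we get
$$\|\chi_iv\|_p^2\le C_p\,\mu^{\frac12-\frac4p}\alpha_i,\qquad\alpha_i=\int_{U_i}\left(\mu|v|^2+|(D-\mu w)v|^2\right)dz .$$
Now $\sum\alpha_i\le C\mu$, while $\alpha_i\le C\mu^{1/2}$ by \eqref{strip}. Hence
$$\|v\|_p^p\le C_p\,\mu^{\frac p4-2}\sum_i\alpha_i^{p/2}\le C_p\,\mu^{\frac p2-\frac32}.$$
Finally, for $\rho\le\mu^{-1/2}$, the case $p=6$ and H\"older's inequality bound the integral of $|v|^2$ on a disc of radius $\rho$ by $C\rho^{4/3}\mu^{1/2}\le C\rho^{1/3}$. For larger $\rho$ we use \eqref{strip}.
\end{proof}

\begin{proposition}\label{eigen}
Let $j$ be large, $h\in\mathcal B$ and $\mu\in[\lambda/2,3\lambda]$. Every normalized solution $\eta\in\Hh\cap H^1$ of $(D_0+V)\eta=\mu e^\phi\eta$ satisfies
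\begin{equation}\label{est}
\|\eta\|_4\le C\lambda^{\frac3{16}},\quad\|\eta\|_\infty\le C\lambda^t,\quad\|\eta\|_{H^1}\le C\lambda,\quad\big\||\eta|^2\big\|_{H^{-7/8}}\le C .
\end{equation}
\end{proposition}

\begin{proof}
We cover $S^2$ with finitely many conformal charts in which $g_0=e^{2\varphi}|dz|^2$ and $\varphi$ is small. In a suitable unitary frame of $E$, the operator $D_0$ equals $e^{-\varphi}D$ up to a bounded term. After multiplying $\eta$ by a cut-off function, we apply Lemma \ref{euclid} with $w$ an extension of $e^{\phi+\varphi}$. Setting $\mathcal M=1+\|V\eta\|_2$, we obtain
$$\|\eta\|_p\le C_p\,\lambda^{\frac12-\frac3{2p}}\mathcal M,\qquad 6\le p<\infty .$$
By \eqref{bounds} we have $|V|\le C(1+|B^\sharp|)$. By \eqref{Zsmall} and the Sobolev embedding, $\|B^\sharp\|_{2p/(p-2)}\le C_p\lambda^{2/p-t}$. Therefore
$$\mathcal M\le C+C_p\,\lambda^{\frac12+\frac1{2p}-t}\mathcal M .$$
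The exponent is negative for $p=30$, so $\mathcal M\le C$ when $j$ is large.

The $H^1$ bound now follows from the equation, and the $L^4$ bound by interpolation between $L^2$ and $L^6$. The equation also gives
$$\|\eta\|_{W^{1,3}}\le C\lambda\|\eta\|_3+C\|V\|_4\|\eta\|_{12}\le C\lambda^2 .$$
We insert this in the Gagliardo-Nirenberg inequality $\|\eta\|_\infty\le C_p\|\eta\|_p^{1-\vartheta}\|\eta\|_{W^{1,3}}^\vartheta$, where $\vartheta=6/(p+6)$. Since $t>\frac12$, a large fixed $p$ gives the $L^\infty$ bound.

Lastly, by Lemma \ref{euclid} the measure with density $|\eta|^2$ gives mass at most $C\rho^{1/3}$ to discs of radius $\rho$. Hence its energy for the kernel $\operatorname{dist}^{-1/4}$ is bounded. Up to a constant, this kernel dominates that of $(1-\Delta)^{-7/8}$, and the last estimate follows.
\end{proof}

We say that a pair $(h,\eta)$ is \emph{admissible} if $h\in\mathcal B$, the spinor $\eta$ is normalized, its quotient $\mu$ lies in $[\lambda/2,3\lambda]$, and \eqref{est} holds with $2C$ in place of $C$. At such pairs, $Q$ governs the gradient of $F$ in the directions of $X^-\oplus X^+$.

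\begin{proposition}\label{gradient}
One can fix $r$ small and then $L$ large so that the following holds for all large $j$. For every admissible pair there is $\mathcal R\in X^-\oplus X^+$, with $\|\mathcal R\|\le r/2$, such that
$$\mu^{-1}d_hF[\dot h]=2Q(h^-+h^++\mathcal R,\dot h)\qquad\text{for all }\dot h\in X^-\oplus X^+ .$$
\end{proposition}

\begin{proof}
Consider first a linear form $\int(f^1\dot\phi+f^2\dot N+f^3\dot B)$. We may assume $\int f^3=0$, and then the form equals
$$\int\left((f^1+2f^3)\dot\phi+(f^2-3f^3)\dot u+f^3\dot\beta\right).$$
By \eqref{phi}, \eqref{Q} and \eqref{lowphi}, its restriction to $X^-\oplus X^+$ is $2Q(\mathcal R,\cdot)$, where the $\beta$ component of $\mathcal R$ is $-f^3$. The components $x_l,y_l$ of $\mathcal R$ are bounded in $L^2$ by
$$C\gamma_l^{-1}\|(f^2-3f^3)_l\|_2+C\,\mathbf 1_{\{l>L\}}\,l^{-2}\|(f^1+2f^3)_l\|_2 .$$
Let $\Pi$ be the projection on the degrees $l>L$, and let $\gamma^{-1}$ be the multiplier $(\gamma_l^{-1})$. When $\lambda^t\ge(1+L)^s$ we have $\|\gamma^{-1}f\|_{H^s}\le C\|f\|_Y$. Therefore
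\begin{equation}\label{R}
\|\mathcal R\|\le C\left(\|\Pi f^1\|_{H^{s-2}}+\|\gamma^{-1}f^2\|_{H^s}+\|f^3\|_Y\right).
\end{equation}
We also note that $\|\gamma^{-1}f\|_{H^s}\le\min\{\|f\|_{H^s},CL\|f\|_{H^{s-1}}\}$.

We apply this to $\mu^{-1}d_hF-2Q(h,\cdot)$. By \eqref{expansion} and \eqref{dF} there are three contributions.

\emph{The term $f^1=2\phi-Se^\phi|\eta|^2$.} It is bounded in $H^{-7/8}$, so it contributes at most $CL^{s-9/8}$ to \eqref{R}.

\emph{The terms $f^i=\partial_i\Phi(\phi,u,B-1)$.} With $B^\flat$ in place of $B$ they are $O(r^2)$ in the algebra $H^s$. For $i=3$ the difference is $B^\sharp$ times a function which is $O(r)$ in $H^s$, hence it is $O(r^2)$ in $Y$. For $i=1,2$ the difference is a combination of $B^\sharp$ and $(B^\sharp)^2$ with coefficients bounded in $H^s$. This is $o(1)$ in $H^{s-1}$, because $\|B^\sharp\|_{H^{s/2}}=o(1)$ by \eqref{Zsmall}. The contribution is at most $Cr^2+o(1)$.

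\emph{The terms containing $q_0,q_1,q_2$.} By \eqref{est}, $\|q_i\|_2\le C\lambda^{-5/8}$ and $\|q_i\|_{H^1}\le C\lambda^t$. By interpolation,
$$\|q_i\|_{H^t}+\lambda^t\|q_i\|_2\le C\lambda^{t^2-\frac58(1-t)}+C\lambda^{t-\frac58}=o(1).$$
Thus $q_0$ and $q_1$ are $o(1)$ in $Z$, the function $\mathcal K^*q_2$ is $o(1)$ in $H^s$, and $Bq_0$ is $o(1)$ in $H^{s-1}$. Hence the corresponding $f^1,f^2$ are $o(1)$ in $H^{s-1}$, and $f^3$ is $o(1)$ in $Y$.

Altogether $\|\mathcal R\|\le Cr^2+CL^{s-9/8}+o(1)$, and the statement follows.
\end{proof}

\section{Existence of infinitely many solutions on spherical space forms}

From now on $r$ and $L$ are fixed. We will use a finite-dimensional linking principle. It is a version of Morse theory in an isolating block \cite{Co}, with the usual index bound \cite{LS}.

\begin{lemma}\label{morse}
Let $\mathcal P$ be a closed manifold and let $\B_-,\B_+$ be closed Euclidean balls. Set $\mathcal N=\mathcal P\times\B_-\times\B_+$ and $\mathcal N_-=\mathcal P\times\partial\B_-\times\B_+$. Let $G$ be a smooth function on $\mathcal N$ and let $c_1<c_2$. Assume that:
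\begin{itemize}
\item[a)] at every $(p,z_-,z_+)\in\partial\mathcal N$ where $c_1\le G\le c_2$, there is a vector $v$ with $dG[v]<0$, which points strictly out of $\B_-$ if $z_-\in\partial\B_-$, and strictly into $\B_+$ if $z_+\in\partial\B_+$;
\item[b)] there are a relative $d$-cycle $\mathcal C$ of $(\mathcal N,\mathcal N_-)$, with $\mathbb Z_2$ coefficients, and a compact set $K\subset\mathcal N\setminus\mathcal N_-$ meeting every relative cycle homologous to $\mathcal C$, such that $G<c_2$ on $\mathcal C$ and $G>c_1$ on $K$.
\end{itemize}
Then $G$ has an interior critical point with $c_1\le G\le c_2$ and Morse index at most $d$.
\end{lemma}

\begin{proof}
The assumptions are stable under $C^2$-small perturbations of $G$. The conclusion passes to $C^2$ limits, since the index is lower semicontinuous and a) excludes critical points on the boundary. So we may assume that $G$ is a Morse function and that $c_1,c_2$ are regular values.

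The conditions on $v$ are convex. By a partition of unity we obtain a negative gradient-like field on $\{c_1\le G\le c_2\}$ whose flow leaves $\mathcal N$ only through $\mathcal N_-$, and does so transversally. We stop the flow on $\mathcal N_-$ and apply the usual deformation argument. Up to homotopy, $\{G\le c_2\}\cup\mathcal N_-$ is then obtained from $\{G\le c_1\}\cup\mathcal N_-$ by attaching one cell for each critical point, of dimension equal to its index. If no cell had dimension $d$, the cycle $\mathcal C$ would be homologous to a relative cycle in $\{G\le c_1\}\cup\mathcal N_-$. This set does not meet $K$, a contradiction.
\end{proof}

We now introduce a Galerkin approximation. For $n>\lambda$, let $X_n\subset X$ be the subspace defined by the degrees $l\le n$. We put $X_n^\pm=X_n\cap X^\pm$ and $\B_n^\pm=X_n\cap\B^\pm$. Let $(\eta_i)_{i\ne0}$ be an orthonormal basis of $\Hh$ made of eigenspinors of $D_0$, ordered increasingly, with positive eigenvalues for $i>0$. Let $\Hh_m$ be the span of the $\eta_i$ with $|i|\le m$, and let $P_m$ be the projection on it.

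The critical points of $F(h,\cdot)$ on the complex projective space $\mathbb P(\Hh_m)$ are the solutions of
\begin{equation}\label{galerkin}
P_m(D_0+V-\mu e^\phi)\eta=0,\qquad\eta\in\Hh_m .
\end{equation}
For fixed $j$ and $n$, consider the normalized solutions with $h\in\mathcal B\cap X_n$ and $\mu\in[\lambda/2,3\lambda]$. They are bounded in every Sobolev space uniformly in $m$, because $P_m$ commutes with $D_0$ and the coefficients range in a compact set of smooth functions. As $m\to\infty$ they subconverge smoothly to true eigenspinors. Hence, by Proposition \ref{eigen}, \emph{all these pairs $(h,\eta)$ are admissible if $m$ is large, depending on $j$ and $n$}. We always take $m>j$ this large. The constants below do not depend on $n$ and $m$.

We have no information on the gradient along $X^0$. We therefore replace $\B^0$ by its double, the sphere
$$\mathbb S=\{(h^0,\tau)\in X^0\times\R:\ \|h^0\|^2+\tau^2=r^2\}.$$
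We let $G(h^0,\tau,[\eta],h^-,h^+)=F(h,\eta)$ on
$$\mathcal N=\big(\mathbb S\times\mathbb P(\Hh_m)\big)\times\B_n^-\times\B_n^+ .$$

\begin{lemma}\label{link}
For large $j$, the function $G$ has an interior critical point with $\lambda-C\sqrt\lambda\le G\le2\lambda$, whose Morse index is at most
$$d=\dim X^0+\dim X_n^-+2(m+j-1).$$
\end{lemma}

\begin{proof}
We apply Lemma \ref{morse} with $c_1=\lambda-C_1\sqrt\lambda$ and $c_2=2\lambda$, where $C_1$ is a large constant. Between these levels we have $\mu\in[\lambda/2,3\lambda]$.

Let us check a). If $d_\eta F\ne0$, we take $\dot h=h^--h^+$ and add a large multiple of the negative gradient in $\eta$. If $d_\eta F=0$, the pair is admissible. Let $z$ be the projection of $h^-+h^++\mathcal R$ on $X_n$, with $\mathcal R$ given by Proposition \ref{gradient}, and take $\dot h=z^--z^+$. Since $\|\mathcal R\|\le r/2$, at a boundary point this vector is not zero and has the required directions. Moreover,
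$$\mu^{-1}d_hF[\dot h]=2Q(z^-)-2Q(z^+)<0 .$$

To check b), we define $\Lambda:X_n^+\to X_n^-$ by $y_0=0$, $\beta=0$ and $y_l=\frac{l-1}{l+1}x_l$ for $l>L$. It maps $\B_n^+$ into the interior of $\B_n^-$. We set
\begin{align*}
\mathcal C&=\mathbb S\times\mathbb P(\operatorname{span}\{\eta_i:-m\le i\le j\})\times\B_n^-\times\{0\},\\
K&=\{(0,r)\}\times\mathbb P(\operatorname{span}\{\eta_i:j\le i\le m\})\times\{(\Lambda x,x):x\in\B_n^+\}.
\end{align*}
Then $\mathcal C$ is a relative $d$-cycle. The manifold $K$ has complementary dimension, it misses $\mathcal N_-$, and its boundary lies over $\partial\B_n^+$. The two meet transversally at exactly one point. By invariance of the intersection number modulo two, $K$ meets every relative cycle homologous to $\mathcal C$.

It remains to estimate $G$. By the embedding $H^{1/4}\subset L^{8/3}$,
$$|(V\eta,\eta)|\le\|V\|_4\|\eta\|_{8/3}^2\le C(|D_0|^{1/2}\eta,\eta).$$
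On $\mathcal C$ this gives $G\le(1+Cr)(\lambda+C\sqrt\lambda)<2\lambda$. On $K$ we have $\phi=0$ by \eqref{phi}, and so $\mu\ge\lambda-C\sqrt\lambda$. On $K$ we also have $\int u=0$ and $B=1-3u$. Hence
$$S=\frac32-\frac12\int(1+u)^3(1-3u)^2=1+\int\left(3u^2+O(|u|^3)\right)\ge1,$$
and $G>c_1$ on $K$ if $C_1$ is large.
\end{proof}

The next lemma turns the bound on the index into a bound on the eigenvalue.

\begin{lemma}\label{index}
If $m$ is large enough, depending on $j$ and $n$, the critical point of Lemma \ref{link} satisfies
$$\mu\le(1+o(1))\,\lambda\,A(\phi)^{-1/2}.$$
\end{lemma}

\begin{proof}
Let $\delta=\lambda^{-1/10}$. For the given $h$, let $\mathcal V\subset\Hh_m$ be the span of the eigenvectors of \eqref{galerkin} with eigenvalue at most $(1-\delta)\mu$. Let $X'\subset X_n$ consist of the variations such that $\dot N=-\dot\phi$, and such that $\dot\phi$ and $\dot B$ contain only degrees $l>\sqrt\lambda$. By \eqref{lowphi}, $X'\subset X^-\oplus X^+$ for large $j$. Counting spherical harmonics, we have
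\begin{equation}\label{dim}
\dim X'\ge\dim X^0+\dim X_n^--C\lambda .
\end{equation}

\emph{Step 1: the Hessian is negative definite on $X'\oplus\mathcal V$.} We differentiate along the line through $(h,\eta)$ with direction $(\dot h,\dot\eta)\in X'\oplus\mathcal V$. We put $|\dot h|_*^2=\|\nabla\dot\phi\|_2^2+\|\dot B\|_2^2$. By the embedding $H^{1/2}\subset L^4$ and by \eqref{est},
$$\|\dot\phi\|_4\le C\lambda^{-1/4}|\dot h|_*,\qquad\|\dot\phi\,\eta\|_2\le C\lambda^{-1/16}|\dot h|_* .$$
Since $B$ is bounded in $L^4$, formula \eqref{S} gives
$$\ddot S=-3\|\nabla\dot\phi\|_2^2-\int N^3e^{-2\phi}\dot B^2+O\left(\int|B\dot B\dot\phi|+B^2\dot\phi^2\right)\le-\frac12|\dot h|_*^2 .$$
Let $U=|\dot a|+|\dot B|+(1+|B|)|\dot\phi|$. Then $|\dot V|\le CU$ and $|\ddot V|\le CU|\dot\phi|$. Also $\|U\|_2\le C|\dot h|_*$, so that $\mu^{-1}\|U\eta\|_2\le C\lambda^{t-1}|\dot h|_*$.

Keeping the number $\mu$ fixed, we set $I=\mu^{-1}((D_0+V)\eta,\eta)$ and $J=\int e^\phi|\eta|^2$. Both are equal to one at the critical point. Hence the second derivative of $\log F$ is at most $\ddot S/S+\ddot I-\ddot J+\dot J^2$. Since $(e^\phi\eta,\dot\eta)=0$, we have $|\dot J|\le C\|\dot\phi\,\eta\|_2$. Moreover,
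\begin{align*}
\ddot I-\ddot J={}&2(I-J)(h,\dot\eta)+4\re\big((\mu^{-1}\dot V-e^\phi\dot\phi)\eta,\dot\eta\big)\\
&+\big((\mu^{-1}\ddot V-e^\phi\dot\phi^2)\eta,\eta\big),
\end{align*}
and the first term is at most $-\delta\|\dot\eta\|_2^2$. So the second derivative of $\log F$ is at most
$$-\frac13|\dot h|_*^2-\delta\|\dot\eta\|_2^2+C\lambda^{-1/16}|\dot h|_*\left(\|\dot\eta\|_2+|\dot h|_*\right).$$
This is negative definite for large $j$, because $\lambda^{-1/8}/\delta\to0$.

\emph{Step 2: counting eigenvalues.} By Step 1, \eqref{dim} and the index bound, we have $\dim_{\mathbb C}\mathcal V<m+j'$, where $j'=j+\lceil C\lambda\rceil$. In other words, the $(m+j')$-th eigenvalue of \eqref{galerkin} is larger than $(1-\delta)\mu$. By Lemma \ref{weyl}, $\lambda^2/j\to c_0$, so $j'/j\to1$.

We endow $\Hh_m$ with the product $(e^\phi\cdot,\cdot)$. Let $H_0$ and $H_1$ be the self-adjoint operators representing the forms of $D_0$ and $V$, so that \eqref{galerkin} is the eigenvalue problem for $H_0+H_1$. From $\|V\eta\|_2^2\le C\|\eta\|_4^2\le C\|\eta\|_2\|D_0\eta\|_2$ we obtain $H_1^2\le C(\lambda^{-1}H_0^2+\lambda)$. The square root is operator monotone, and therefore
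$$H_1\le C\left(\lambda^{-1/2}|H_0|+\lambda^{1/2}\right).$$
The operator $H_0$ has exactly $m$ negative eigenvalues. The inverses of its eigenvalues are the non-zero eigenvalues of $e^{\phi/2}D_0^{-1}P_me^{\phi/2}$. As $m\to\infty$ this operator converges in norm to $e^{\phi/2}D_0^{-1}e^{\phi/2}$, uniformly on $\mathcal B$. So, for large $m$, the $(m+j')$-th eigenvalue of $H_0$ is at most $\lambda_{j'}(\phi)+1$. By the min-max principle,
$$(1-\delta)\mu\le(1+C\lambda^{-1/2})(\lambda_{j'}(\phi)+1)+C\lambda^{1/2}.$$
By \eqref{bounds}, $\phi$ lies in a fixed compact subset of $C^0$, and Lemma \ref{weyl} gives the conclusion.
\end{proof}

We can now remove the approximation.

\begin{proposition}\label{limit}
For every large $j$ there is an admissible pair $(h_j,\hat\eta_j)$, with quotient $\mu_j$, such that $(D_0+V)\hat\eta_j=\mu_je^{\phi}\hat\eta_j$ and:
\begin{itemize}
\item[i)] $d_hF$ vanishes on $X^-\oplus X^+$, and it vanishes on all of $X$ if $\|h_j^0\|<r$;
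\item[ii)] $S\mu_j\ge(1-o(1))\lambda$ and $\mu_j\le(1+o(1))\lambda A^{-1/2}$.
\end{itemize}
Here $V$, $\phi$, $S$ and $A$ are evaluated at $h_j$.
\end{proposition}

\begin{proof}
We fix $j$. We take the critical points of Lemmas \ref{link} and \ref{index}, with $n\to\infty$ and $m=m(n)\to\infty$. Along a subsequence, $h$ converges weakly in $X$ and $\eta$ converges weakly in $H^1$. Then $\phi$, $N$ and $a$ converge in $C^0\cap H^1$, the function $B$ converges in $L^4$, and $\eta$ converges in $H^{1/2}$ and in every $L^p$ with $p<\infty$. This suffices to pass to the limit in $S$, $A$ and $\mu$, and also in \eqref{galerkin} and \eqref{dF} for test functions with a finite expansion. Such test functions are dense.

If the limit satisfies $\|h^0\|<r$, the same holds for large $n$, since $X^0$ has finite dimension. At such points the projection $\mathbb S\to\B^0$ is a local diffeomorphism, so $d_hF$ vanishes on $X^0$ too.
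\end{proof}

The following sharp inequality will exclude the case $\|h_j^0\|=r$.

\begin{lemma}\label{rigid}
Let $\phi\in H^2$, with $\phi_0=\phi_1=0$ and $\|\phi\|_\infty\le\frac12$. Let $N>0$ be continuous, and let $B\in L^4$ with $\int B=1$. Assume that, for a constant $c$,
\begin{equation}\label{limiteq}
1-\Delta\phi=N^2B^2e^{-2\phi},\qquad N^3Be^{-2\phi}=c .
\end{equation}
Then $S\le A(\phi)^{1/2}$, with equality only if $\phi=0$ and $N=B=1$.
\end{lemma}

\begin{proof}
Since $\int B=1$, we have $c>0$, and so $B$ is a positive probability density. The equations give $1-\Delta\phi=cB/N$ and $e^{2\phi}=N^3B/c$. Hence
$$S=c,\qquad c\int N^{-1}B=1,\qquad cA=\int N^3B .$$
By Jensen's inequality, $\int N^3B\ge(\int N^{-1}B)^{-3}=c^3$. This means $A\ge S^2$.

If equality holds, then $N\equiv c$ and $A=c^2$, so that $1-\Delta\phi=B=e^{2\phi}/A$. Since $\int\phi=0$, we have $A\ge1$. Testing the equation with $\phi$, we get
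$$6\|\phi\|_2^2\le\|\nabla\phi\|_2^2=\frac1A\int\phi\,(e^{2\phi}-1)\le2e\|\phi\|_2^2 .$$
Thus $\phi=0$, and then $N=B=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $(\phi^j,N^j,B^j)$ be the functions corresponding to $h_j$. By \eqref{bounds} they are bounded in $H^{s+1}\times H^s\times H^t$. So every subsequence has a further subsequence converging in $H^2\times C^0\times L^4$ to some $(\phi,N,B)$.

By \eqref{lowphi}, every smooth variation with $\dot\phi=0$ belongs to $X^-\oplus X^+$. We use such a variation in \eqref{dF}, and we recall that $\|q_i\|_2\to0$. It follows that the limit is critical for $S$ with respect to $N$ and $B$, that is, it solves \eqref{limiteq}. By Proposition \ref{limit} ii), it also satisfies $S\ge A^{1/2}$. Lemma \ref{rigid} gives $(\phi,N,B)=(0,1,1)$. Hence the whole sequence converges to this limit, and $\mu_j/\lambda_j(0)\to1$.

By \eqref{phi}, the coordinates of $h_j^0$ are $-\frac14p_l\,\phi^j_l$, for $2\le l\le L$. Therefore $h_j^0\to0$. For large $j$, the differential $d_hF$ then vanishes on all of $X$, and Proposition \ref{reduction} provides a non-trivial solution $(g_j,\psi_j)$ of \eqref{DE}. Its energy is $\frac43\operatorname{Vol}(M,\bar g)S(h_j)\mu_j$, and $\mu_j^{-2}g_j\to\bar g$ uniformly. Since $S(h_j)\to1$ and $\mu_j^2/j\to c_0$, this proves i) and ii).

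To prove iii), assume that $R_{g_j}=|\psi_j|^2$ is constant along a subsequence. We work with $g=\mu_j^{-2}g_j$ and with the multiple $\psi$ of $\psi_j$ of unit length. The constant $R_g$ is bounded, because the volume and the total scalar curvature of $g$ converge. The function $|\hat\eta_j|^2$ is a multiple of $N^je^{\phi^j}$, so by the normalization it is uniformly bounded. Then \eqref{EL} and $\int B^j=1$ show that $B^j$ is bounded in $L^\infty$, and that $N^j$ is bounded in $W^{2,4}\subset C^1$. The difference $\nabla_\xi\psi-\mathcal L_\xi\psi$ is given by Clifford multiplication with a fixed multiple of $d(N^2(\theta+a))$. Therefore $|\nabla_{e_3}\psi|\le C$.

An eigenspinor of unit length in dimension three satisfies $\nabla_v\psi=-\mathcal A(v)\cdot\psi$, where $\mathcal A$ is symmetric and its trace is the eigenvalue \cite[Lemma 3.5]{KF}. Thus, using \eqref{SL},
$$\operatorname{tr}\mathcal A=\mu_j,\qquad|\mathcal Ae_3|\le C,\qquad|\mathcal A|^2=\mu_j^2-\frac14R_g .$$
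The horizontal block of $\mathcal A$ is circle invariant, so it defines a symmetric tensor on $S^2$. Since $S^2$ has no line field, its two eigenvalues coincide at some point. At this point $|\mathcal A|^2\le\frac12(\mu_j+C)^2+C$, which is a contradiction for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume i). Then $\pi_1(M)$ is finite by Theorem \ref{obstruction}. By Perelman's theorem \cite{MT}, a closed three-manifold with finite fundamental group is diffeomorphic to a spherical space form, so iii) holds.

Assume iii). Theorem \ref{existence} gives non-trivial solutions with energy tending to infinity. The energy of a solution is its total scalar curvature, so infinitely many of the metrics are pairwise non-isometric. This is ii), which clearly implies i).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AB} B. Ammann, C. B\"ar, The Dirac operator on nilmanifolds and collapsing circle bundles, Ann. Global Anal. Geom. 16 (1998), 221--253.
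\bibitem{BL} A. Bahri, P.-L. Lions, Morse index of some min-max critical points. I. Application to multiplicity results, Comm. Pure Appl. Math. 41 (1988), 1027--1037.
\bibitem{Be} F. A. Belgun, The Einstein-Dirac equation on Sasakian 3-manifolds, J. Geom. Phys. 37 (2001), 229--236.
\bibitem{BM} W. Borrelli, A. Maalaoui, Some properties of Dirac-Einstein bubbles, arXiv:2005.04787.
\bibitem{BG} J.-P. Bourguignon, P. Gauduchon, Spineurs, op\'erateurs de Dirac et variations de m\'etriques, Comm. Math. Phys. 144 (1992), 581--599.
\bibitem{BH} J. Br\"uning, E. Heintze, Representations of compact Lie groups and elliptic operators, Invent. Math. 50 (1979), 169--203.
\bibitem{CR} G. Carron, C. Rose, Geometric and spectral estimates based on spectral Ricci curvature assumptions, arXiv:1808.06965.
\bibitem{Co} C. Conley, Isolated invariant sets and the Morse index, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.
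\bibitem{Ed} M. Eddaoudi, Critical metrics for the Dirac-Yamabe eigenvalue ratio and Einstein-Dirac equations, arXiv:2610.33825.
\bibitem{FSY} F. Finster, J. Smoller, S.-T. Yau, Particlelike solutions of the Einstein-Dirac equations, Phys. Rev. D 59 (1999), 104020.
\bibitem{Fr} T. Friedrich, Solutions of the Einstein-Dirac equation on Riemannian 3-manifolds with constant scalar curvature, arXiv:math/0002182.
\bibitem{GMM} C. Guidi, A. Maalaoui, V. Martino, Existence results for the conformal Dirac-Einstein system, arXiv:2001.07412.
\bibitem{Kim} E. C. Kim, A local existence theorem for the Einstein-Dirac equation, arXiv:math/0209335.
\bibitem{KF} E. C. Kim, T. Friedrich, The Einstein-Dirac equation on Riemannian spin manifolds, J. Geom. Phys. 33 (2000), 128--172; numbering as in arXiv:math/9905095.
\bibitem{LS} A. C. Lazer, S. Solimini, Nontrivial solutions of operator equations and Morse indices of critical points of min-max type, Nonlinear Anal. 12 (1988), 761--775.
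\bibitem{MM} A. Maalaoui, V. Martino, Characterization of the Palais-Smale sequences for the conformal Dirac-Einstein problem and applications, arXiv:1705.05260.
\bibitem{MM2} A. Maalaoui, V. Martino, Compactness of Dirac-Einstein spin manifolds and horizontal deformations, arXiv:2203.14163.
\bibitem{MM4} A. Maalaoui, V. Martino, A conformally invariant Dirac-type equation on compact spin manifolds: the effect of the geometry, arXiv:2604.08738.
\bibitem{MT} J. Morgan, G. Tian, Ricci flow and the Poincar\'e conjecture, Clay Mathematics Monographs 3, Amer. Math. Soc., 2007.
\bibitem{Sc} P. Scott, The geometries of 3-manifolds, Bull. London Math. Soc. 15 (1983), 401--487.
\bibitem{SY} Y. Shen, R. Ye, On the geometry and topology of manifolds of positive bi-Ricci curvature, arXiv:dg-ga/9708014.
\bibitem{Sm} H. F. Smith, Sharp $L^2\to L^q$ bounds on spectral projectors for low regularity metrics, Math. Res. Lett. 13 (2006), 967--974.
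\bibitem{So} C. D. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds, J. Funct. Anal. 77 (1988), 123--138.
\bibitem{St} E. M. Stein, Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals, Princeton Univ. Press, 1993.
\bibitem{XXY} K. Xu, T. Xu, M. Yang, Coupling perturbations of the conformal Einstein-Dirac system on round spheres, arXiv:2610.32172.
\end{thebibliography}

\end{document}
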